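\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}\newcommand{\cS}{\mathcal S}\newcommand{\cM}{\mathcal M}
\newcommand{\fa}{\mathfrak a}\newcommand{\fr}{\mathfrak r}\newcommand{\fp}{\mathfrak p}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newenvironment{claim}[1]{\par\medskip\noindent{\bf #1.}\ \itshape}{\par\medskip}

\begin{document}
\title{The local limit theorem for Kesten's Cauchy law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kesten showed that the discrepancy of $N$ steps of a random circle rotation, divided by $\log N$, is asymptotically Cauchy. We prove the local form of this law, for every interval and uniformly in the target value. It follows from a mixing property of skew products over rotations, valid for a wide class of discontinuous cocycles of bounded variation. We also obtain a conditional version, with a random limit density, and a version for suspended flows.
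\end{abstract}
\maketitle

\section*{\S0 Introduction}

\subsection*{Cocycles over a random rotation}
Let $\T=\R/\Z$. An angle $\alpha\in\T$ and a function $f:\T\to\R^\kappa$ of mean zero generate the {\it cocycle}
$$f_N(x):=\sum_{n=0}^{N-1}f(x+n\alpha).$$
We choose $(\alpha,x)$ uniformly in $\T^2$ and write $\PP$, $\E$ for probability and expectation. Unless stated otherwise, $t:=\log N$.

\subsection*{Kesten's law}
Kesten \cite{K1,K2} proved that $f_N/t$ converges in distribution to a Cauchy variable when $f=1_{[0,r)}-r$ or $f(x)=\{x\}-\frac12$. Borda \cite{Bo} showed that for intervals the scale is $\frac1{3\pi}$, whatever $r$. Dolgopyat and Fayad \cite{DF1} obtained a Cauchy law for random boxes in $\T^d$ from a Poisson limit for the small denominators.

\subsection*{Local limit theorems}
These laws do not see events of probability about $1/t$, such as the event that exactly $k$ of the $N$ points fall in $[0,r)$. Their local versions belong to the open questions on toral translations surveyed in \cite{DF2}, and we know of no case that has been settled. Existing local estimates concern a fixed angle of special type and the Gaussian scale $\sqrt t$; see \cite{AK,ADDS}, and \cite{DS2} for recent work on the same skew products.

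Suppose that $f$ takes values in a coset of a closed subgroup $\G\le\R^\kappa$ which spans $\R^\kappa$. Normalize the Haar measure $m_\G$ to agree asymptotically with volume on large balls. Call $U\subset\G$ {\it regular} if it is bounded and its boundary in $\G$ is null. We say that $f$ is {\it locally mixing with limit $\cS$} if $\cS$ has a continuous density $p_\cS$ and, as $N\to\infty$,
\begin{multline*}\tag{\tt Mix-LLT}
t^\kappa\,\PP(\alpha\in E,\ x\in A,\ x+N\alpha\in B,\ f_N(x)\in z+U)\\
=|E|\,|A|\,|B|\,m_\G(U)\,p_\cS(z/t)+o(1)
\end{multline*}
uniformly in $z\in Nf(0)+\G$, for all Borel sets $E$, arcs $A,B$ and regular $U$. This is a property of the skew product $(\alpha,x,w)\mapsto(\alpha,x+\alpha,w+f(x))$, modelled on the $(\cS,b)$-mixing of Aaronson and Terhesiu \cite{AT}. The ordinary local limit theorem is the case $E=A=B=\T$.

\subsection*{What's new}
We prove ({\tt Mix-LLT}) for a class of functions containing both of Kesten's examples and every nonzero real step function of mean zero (theorem 1). In particular, for every $0<r<1$ and uniformly in $k\in\Z$,
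\begin{multline*}\tag{$\bigstar$}
\PP\big(\#\{0\le n<N:\ x+n\alpha\in[0,r)\}=k\big)\\
=\frac{3\log N}{\log^2N+9\pi^2(k-Nr)^2}+o\Big(\frac1{\log N}\Big).
\end{multline*}
Theorem 2 identifies the local limit conditioned on $\alpha$, and theorem 3 treats cocycles over suspended flows. We do not treat tori of dimension $d\ge2$, where the local question remains open.

\section*{\S1 Background}

\subsection*{Continued fractions}
Write $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance from $x$ to $\Z$. Let $\alpha=[0;a_1,a_2,\dots]$ have convergents $p_k/q_k$, with $q_{-1}=0$, $q_0=1$. Put $\eta_k:=q_k\alpha-p_k$, which has sign $(-1)^k$, and $\rho_k:=q_{k-1}/q_k$. We use the following classical facts \cite{Kh}:
$$q_{k+2}\ge2q_k,\qquad a_{k+1}<\frac1{q_k|\eta_k|}<a_{k+1}+2,$$
and $\|n\alpha\|\ge|\eta_k|$ for $0<n<q_{k+1}$. By Legendre's theorem, $p/q$ equals a convergent whenever $|q\alpha-p|<\frac1{2q}$.

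The atoms of $\F_k:=\sigma(a_1,\dots,a_k)$ are intervals of length between $\frac12q_k^{-2}$ and $q_k^{-2}$. Given $\F_k$, the remainder $\alpha_k:=[0;a_{k+1},\dots]$ has density $(1+\rho_k)(1+\rho_ks)^{-2}\in[\frac12,2]$ on $[0,1]$. Hence
\begin{equation*}\tag{$\clubsuit$}
\PP(a_{k+1}\ge m\mid\F_k)=\frac{1+\rho_k}{m+\rho_k},\qquad
\E\big((a_{k+1}+1)^{1/2}\mid\F_k\big)\le C_0
\end{equation*}
with an absolute constant $C_0>1$. In particular $\E(q_k^{1/2})\le C_0^k$.

We also use one result of metric number theory.

\begin{claim}{Counting theorem (Aistleitner, Borda and Hauke \cite{ABH})}
Let $\omega:\mathbb N\to[0,\frac12]$ and suppose that $\Omega(Q):=\sum_{q\le Q}2\varphi(q)\omega(q)/q\to\infty$, where $\varphi$ is Euler's function. For a.e.\ $\alpha$, the number of coprime pairs $(p,q)$ with $1\le q\le Q$ and $|q\alpha-p|\le\omega(q)$ is asymptotic to $\Omega(Q)$.
\end{claim}

\subsection*{Jumps}
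From now on $f$ is right continuous, of bounded variation and of mean zero. Put $\nu:=df$ and $V:=|\nu|(\T)$. The {\it jumps} of $f$ are the atoms $\Delta_j\in\R^\kappa$ of $\nu$, located at points $\beta_j$. The index set $\mathcal J$ is at most countable, and $\beta:=(\beta_j)\in\T^{\mathcal J}$.

\subsection*{Test functions}
Let $\G^\perp:=\{\xi\in\R^\kappa:\ip{\xi}{\G}\subset2\pi\Z\}$, a discrete group. Let $\mathcal H$ consist of the real functions
$$\chi(w)=\int e^{i\ip\xi w}\check\chi(\xi)\,d\xi\quad\text{with}\quad\check\chi\in C_c(\R^\kappa),\ \ \chi(w)=O(|w|^{-\kappa-1}).$$
Poisson summation gives $m_\G(\chi)=(2\pi)^\kappa\sum_{\xi\in\G^\perp}\check\chi(\xi)$.

For regular $U$ there are $\chi^\pm\in\mathcal H$ with $\chi^-\le1_U\le\chi^+$ on $\G$ and $m_\G(\chi^+-\chi^-)$ arbitrarily small. Indeed, this can be done with functions in $C_c^\infty$. These lie within $\epsilon(1+|w|)^{-\kappa-1}$ of members of $\mathcal H$. Finally, $(1+|w|)^{-\kappa-1}$ is comparable to its convolution with a nonnegative, nonzero Schwartz function in $\mathcal H$. Similarly, indicators of arcs lie between trigonometric polynomials with close integrals. We call the use of these approximations {\it sandwiching} (cf.\ \cite[Chapter 10]{Br}).

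\subsection*{The limit laws}
By $\varphi(q)/q=\sum_{d\mid q}\mu(d)/d$ and Weyl's theorem, the weak limit
$$\varrho:=\lim_{N\to\infty}\frac{\pi^2}{6\log N}\sum_{q\le N}\frac{\varphi(q)}{q^2}\,\delta_{q\beta}
=\frac{\pi^2}6\sum_{d\ge1}\frac{\mu(d)}{d^2}\,\mathrm{Haar}\big(\overline{\Z d\beta}\big)$$
exists and is a probability on $\T^{\mathcal J}$. With $B_2(z):=\{z\}^2-\{z\}+\frac16$, put
$$H_\gamma(z):=-\frac12\sum_j\Delta_jB_2(z-\gamma_j)=\sum_{l\ne0}\frac{\sum_j\Delta_je(-l\gamma_j)}{(2\pi il)^2}\,e(lz).$$
These functions are uniformly Lipschitz and depend continuously on $\gamma\in\T^{\mathcal J}$.

Let $\Pi=\{(\fa_i,\gamma_i,Y_i)\}$ be the Poisson process on $(0,\infty)\times\T^{\mathcal J}\times\T$ of intensity $\frac{12}{\pi^2}\fa^{-2}d\fa\,\varrho(d\gamma)\,dY$. With independent uniform $Z_i\in\T$, set
$$\cS:=\sum_i\fa_i\big(H_{\gamma_i}(Z_i+Y_i)-H_{\gamma_i}(Z_i)\big).$$
Given $\Pi$, the terms are independent and centred, and $\sum\fa_i^2<\infty$, so the series converges. Its conditional characteristic function is the locally uniformly convergent product
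$$\Psi(u):=\prod_{(\fa,\gamma,Y)\in\Pi}\int_\T e^{i\fa\ip u{H_\gamma(z+Y)-H_\gamma(z)}}dz .$$
Campbell's formula and $\int_0^\infty(1-\cos\fa s)\fa^{-2}d\fa=\frac\pi2|s|$ give $\E\Psi(u)=e^{-\sigma(u)}$, where
\begin{equation*}\tag{$\diamondsuit$}
\sigma(u):=\frac6\pi\iiint\big|\ip u{H_\gamma(z)-H_\gamma(z')}\big|\,dz\,dz'\,\varrho(d\gamma).
\end{equation*}
Thus $\cS$ is symmetric and $1$-stable.

\section*{\S2 Results}

\subsection*{General assumptions}
Let $\HH$ be the closed subgroup generated by the jumps of $f$. We assume:
\begin{itemize}
\item[({\tt J})] the jumps span $\R^\kappa$;
\item[({\tt Af})] for some $v\in\HH$, we have $f(x)-f(0)-xv\in\HH$ for all $x$.
\end{itemize}
Put $\G:=\HH+\R v$, a closed subgroup.

Condition ({\tt Af}) is empty if $\HH=\R^\kappa$. It holds with $v=0$ for step functions. It also holds for piecewise affine functions of constant slope $v$, whose jumps add up to $-v$. Thus $\G=\Z$ for $1_{[0,r)}-r$, and $\G=\R$ for $\{x\}-\frac12$.

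\subsection*{Statements}

\begin{claim}{Theorem 1: local mixing}
Under the general assumptions, $f$ is locally mixing with limit $\cS$.
\end{claim}

\begin{claim}{Corollary}
{\rm (i)} $(\bigstar)$ holds for every $0<r<1$.

{\rm (ii)} If $f=1_{[0,r)}-r$, where $r$ is independent of $(\alpha,x)$ and has a bounded density, then $t\,\PP(f_N\in[a,b])\to3(b-a)$.

{\rm (iii)} If $f(x)=\{x\}-\frac12$, then uniformly in $z\in\R$,
$$t\,\PP(f_N\in z+[a,b])=\frac{4(b-a)}{1+16\pi^2(z/t)^2}+o(1).$$

{\rm (iv)} Every real, piecewise $C^2$ function of mean zero whose jumps have nonzero sum is locally mixing with limit $\cS$, for $\G=\R$.
\end{claim}

\begin{claim}{Theorem 2: conditional local limit}
Under the general assumptions, the law of $\cS$ given $\Pi$ has a.s.\ a continuous density $\fp$. If $z_N\in Nf(0)+\G$ and $z_N/t\to\zeta$, then for every arc $A$ and regular $U$,
$$t^\kappa\,\big|\{x\in A:\ f_N(x)\in z_N+U\}\big|\ \longrightarrow\ |A|\,m_\G(U)\,\fp(\zeta)$$
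in distribution, as a function of $\alpha$. All moments converge.
\end{claim}

We have $\E\fp=p_\cS$. But $\fp$ has a.s.\ finite variance, so $\fp\ne p_\cS$ a.s.

Now let $\fr:\T\to\R$ be right continuous and of bounded variation, with $\inf\fr>0$ and $\int\fr=1$. Give $X:=\{(x,s):0\le s<\fr(x)\}$ its area measure. The {\it renewal cocycle} $\mathcal N(T)$ is the integer $n$ with $\fr_n(x)\le s+T<\fr_{n+1}(x)$. For this $n$, the {\it suspended flow} and the {\it jump cocycle} are
$$\Phi_T(x,s):=(x+n\alpha,\ s+T-\fr_n(x)),\qquad J(T):=f_n(x).$$

\begin{claim}{Theorem 3: suspended flows}
Suppose that $f$ takes values in a closed subgroup $\G$, and that $(f,\fr-1)$ satisfies the general assumptions with group $\G\times\R$. Let $(\alpha,(x,s))$ be uniform in $\T\times X$ and put $t=\log T$. For Borel $E$, rectangles $\mathcal A,\mathcal B\subset X$ and regular $U$,
\begin{multline*}
t^\kappa\,\PP\big(\alpha\in E,\ (x,s)\in\mathcal A\cap\Phi_T^{-1}\mathcal B,\ J(T)\in z+U\big)\\
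=|E|\,|\mathcal A|\,|\mathcal B|\,m_\G(U)\,p_\cS(z/t)+o(1)
\end{multline*}
as $T\to\infty$, uniformly in $z\in\G$.
\end{claim}

An example is $f=1_{[0,1/3)}-1_{[1/3,2/3)}$ over the von Neumann flow with roof $\{x\}+\frac12$.

\subsection*{Methods}
The mixing formulation and the scheme for theorem 3 come from \cite{AT}, where local limits are proved for sums of jumps stopped by a renewal process. There, one establishes mixing of the skew product on a measure determining class, splits off a central term (I), and bounds the remainder (II) by a deviation lemma.

Kesten's sum resembles such a stopped sum. The renewal epochs are the numbers $\log q_k$, the time is $\log N$, and the $k$-th jump has size about $a_{k+1}$. This is the non-normal stable case of \cite{AT}, with exponent $1$. The theorems of \cite{AT} do not apply, because the jumps also depend on $N\alpha$ and the approximation error is unbounded. For theorems 1 and 2 we therefore split by frequency, and we replace the spectral estimates by a cancellation lemma for twisted ergodic sums. In theorem 3 we split by the value of the renewal cocycle, as in \cite{AT}. No weak independence assumption is needed.

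Several other ideas are borrowed. The reduction to a Poisson process of resonances follows \cite{K1,DF1}, and random limit laws of this kind appear in \cite{DS1}. The compensator argument in \S5 is as in \cite{DR}. Isolating one jump at the times $q_k$ is familiar from ergodicity proofs such as \cite{O}, and scale-by-scale contraction of twisted sums from \cite{BS}. The escape lemma uses a drift function in the manner of \cite{EM}.

\subsection*{Plan of the paper}
In \S3 we deduce the results from a conditional limit proposition and a deviation lemma. The proposition is proved in \S4, given a Poisson lemma which is proved in \S5. The deviation lemma, which is the main new estimate, is proved in \S6.

\section*{\S3 Proofs}

\subsection*{Notations}
The letters $C,c$ denote positive constants, independent of $N$, which may change between lines. For $h\in\Z$ and $\xi\in\R^\kappa$, put
$$\psi_{N,h}(\xi):=\int_\T e(hx)\,e^{i\ip\xi{f_N(x)}}dx,\qquad d(\xi):=\operatorname{dist}(\xi,\HH^\perp).$$
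Thus $\psi_{N,h}(\xi)$ is a function of $\alpha$, bounded by $1$.

\begin{claim}{Conditional limit proposition}
The triple $(\alpha,N\alpha,\psi_{N,0}(\cdot/t))$ converges in distribution to $(\alpha,Y_0,\Psi)$, where $Y_0$ is uniform on $\T$ and the three entries are independent. For $h\ne0$, $\psi_{N,h}(\cdot/t)\to0$ in probability. Functions carry the locally uniform topology.
\end{claim}

\begin{claim}{Deviation lemma}
Assume {\rm({\tt J})} and let $R>0$. There are $C,c>0$ such that
$$\E\sup_h|\psi_{N,h}(\xi)|\le Ce^{-c\,d(\xi)\,t}\qquad(N\ge2)$$
whenever $|\xi|=d(\xi)\le R$. Under {\rm({\tt Af})}, this holds for all $|\xi|\le R$.
\end{claim}

Together they give $\E|\Psi(u)|\le Ce^{-c|u|}$. Hence the densities $\fp$ and $p_\cS$ exist, are continuous and vanish at infinity.

\subsection*{Proof of theorem 1}
Fix $h\in\Z$ and $\chi\in\mathcal H$. For $z\in Nf(0)+\G$,
\begin{align*}
\mathcal L_N(z)&:=t^\kappa\int e(hx)\chi(f_N(x)-z)\,dx\\
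&=t^\kappa\int\check\chi(\xi)e^{-i\ip\xi z}\psi_{N,h}(\xi)\,d\xi=:I+II,
\end{align*}
where $I$ is the integral over $[d(\xi)\le M/t]$.

Only finitely many points of $\HH^\perp$ are nearest to a point of the support of $\check\chi$. So Minkowski's inequality and the deviation lemma give, for $p\ge1$,
\begin{equation*}\tag{II}
\big\|\sup_z|II|\big\|_{L^p(d\alpha)}\le C\int_{|u|>M}e^{-c|u|/p}\,du .
\end{equation*}
Taking $M=0$, we see that
\begin{equation*}\tag{$\heartsuit$}
\sup_z|\mathcal L_N(z)|\ \text{ is bounded in every }L^p(d\alpha),\ p<\infty.
\end{equation*}

For large $N$, the domain of $I$ consists of disjoint balls $\{\xi_0+u/t:|u|\le M\}$ with $\xi_0\in\HH^\perp$. If $\xi_0\in\G^\perp$, then $e^{i\ip{\xi_0}{f_N-z}}\equiv1$. Otherwise $l:=\ip{\xi_0}v/2\pi$ is a nonzero integer, and by ({\tt Af}), $e^{i\ip{\xi_0}{f_N(x)}}$ is a constant multiple of $e(lNx)$. The function $e^{i\ip u{f_N}/t}$ has variation at most $MNV/t$, so in this case
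$$|\psi_{N,h}(\xi_0+u/t)|\le\frac{MNV}{2\pi t\,|lN+h|}=O(1/t).$$
By Poisson summation, uniformly in $\alpha$ and $z$,
\begin{equation*}\tag{I}
I=\frac{m_\G(\chi)}{(2\pi)^\kappa}\int_{|u|\le M}e^{-i\ip u{z/t}}\psi_{N,h}(u/t)\,du+o(1).
\end{equation*}

For $h'\in\Z$, the proposition gives
$$\E\big(1_E(\alpha)e(h'N\alpha)\psi_{N,h}(u/t)\big)\to1_{[h=h'=0]}\,|E|\,e^{-\sigma(u)},$$
after approximating $1_E$ in $L^1$ by continuous functions. Let $N\to\infty$ and then $M\to\infty$ in (I) and (II). Uniformly in $z$,
$$\E\big(1_E(\alpha)e(h'N\alpha)\mathcal L_N(z)\big)=1_{[h=h'=0]}\,|E|\,m_\G(\chi)\,p_\cS(z/t)+o(1).$$
The functions $e(hx)e(h'N\alpha)$ are exactly the characters of $(x,x+N\alpha)$, so ({\tt Mix-LLT}) follows by sandwiching. \qed

\subsection*{Proof of theorem 2}
Let $\theta(x,w)$ be a finite linear combination of functions $e(hx)\chi(w)$ with $\chi\in\mathcal H$. By (I), (II) and the proposition,
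$$t^\kappa\int\theta(x,f_N(x)-z_N)\,dx-\frac{\iint\theta\,dx\,dm_\G}{(2\pi)^\kappa}\int_{|u|\le M}e^{-i\ip u\zeta}\psi_{N,0}(u/t)\,du$$
tends to $0$ in probability as $N\to\infty$ and then $M\to\infty$. In the same limit, the last integral converges in distribution to $(2\pi)^\kappa\fp(\zeta)$. Sandwiching extends this to $\theta=1_A\otimes1_U$, and the moments converge by $(\heartsuit)$. \qed

\subsection*{Proof of the corollary}
(i) Here $\gamma=(0,b)$ with $0\le b<1$, and $H_\gamma$ is a tent function. Its values are uniformly distributed on an interval of length $b(1-b)=\frac16-B_2(b)$. By $(\diamondsuit)$,
$$\sigma(1)=\frac2\pi\int\Big(\frac16-B_2(b)\Big)\,d\varrho .$$
For irrational $r$, $b$ is uniform and $\int B_2\,d\varrho=0$. If $r$ has denominator $n>1$, then $\int B_2\,d\varrho$ is a multiple of $\sum_d\mu(d)\gcd(n,d)^2d^{-2}$. This vanishes, as its Euler factor at any prime dividing $n$ is zero. So $\sigma(1)=\frac1{3\pi}$, as in \cite{Bo}. Now take $U=\{0\}$ in theorem 1.

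(ii) By the remark at the end of \S6 and the proof of $(\heartsuit)$, $t$ times the probability in $(\bigstar)$ is bounded, uniformly in $N$ and $k$, by an integrable function of $r$. So we may sum $(\bigstar)$ over $k\in Nr+[a,b]$ and integrate in $r$. The mean number of such $k$ tends to $b-a$.

(iii) Here $H_\gamma=\frac12B_2$ and $\iint|H_\gamma(z)-H_\gamma(z')|\,dz\,dz'=\frac1{24}$. So $\sigma(1)=\frac1{4\pi}$.

(iv) Write $f=f^0+f^1$ with $f^0(x):=-\sum_j\Delta_j(\{x-\beta_j\}-\frac12)$. Theorem 1 applies to $f^0$, with $\G=\R$ and the same $\cS$. The Fourier coefficients of $f^1$ are $O(h^{-2})$. Also $\sum_hh^{-2}\|h\alpha\|^{-1}<\infty$ a.e., because the $\frac23$-powers of the terms have summable integrals. So for a.e.\ $\alpha$ there is $w_\alpha\in C(\T)$, measurable in $\alpha$, with
$$f_N(x)=f^0_N(x)+w_\alpha(x+N\alpha)-w_\alpha(x).$$
Given $\epsilon>0$, discard a set of angles of measure at most $\epsilon$. This can be done so that the rest splits into finitely many Borel sets, on each of which $w_\alpha$ is within $\epsilon$ of one step function. Apply theorem 1 on these sets and on the arcs of constancy, with $U$ translated and then enlarged or shrunk by $2\epsilon$.

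The discarded angles contribute $O(\sqrt\epsilon)$ by $(\heartsuit)$ for $f$ itself. Here we take $\chi\ge1_U$ with $\check\chi$ supported so near $0$ that only ({\tt J}) is needed. Let $\epsilon\to0$. \qed

\subsection*{Proof of theorem 3}
Write $\mathcal A=A\times I_0$, $\mathcal B=B\times I_1$, and let $\widetilde p$ be the limit density for $(f,\fr-1)$. The event in the theorem is the disjoint union, over the values $n$ of $\mathcal N(T)$, of
$$[\alpha\in E,\ x\in A,\ s\in I_0,\ x+n\alpha\in B,\ f_n\in z+U,\ \fr_n\in T+s-I_1].$$
Split $t^\kappa$ times its probability as $I+II$, where $I$ collects the terms with $|n-T|\le Mt$. Theorem 1 for $(f,\fr-1)$ turns $I$ into a Riemann sum of mesh $1/t$. Uniformly in $z$,
$$I=|E|\,|\mathcal A|\,|\mathcal B|\,m_\G(U)\int_{-M}^M\widetilde p(z/t,y)\,dy+o(1).$$

To bound $II$, take $\chi\in\mathcal H$ with $\chi\ge1_U$. Take also a Schwartz function $\chi_1\ge0$ on $\R$, with compactly supported Fourier transform and $\chi_1\ge1$ on $[-\sup\fr,\sup\fr]$. Then
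$$II\le t^\kappa\int|\check\chi(\xi)|\sum_{|n-T|>Mt}|\Theta_n(\xi)|\,d\xi,$$
where $\Theta_n(\xi):=\E\big(e^{i\ip\xi{f_n}}\chi_1(\fr_n-T)\big)$. We estimate $\Theta_n$ in two ways.

First, express $\chi_1$ by its Fourier transform and integrate the deviation lemma over the last frequency. This gives
$$|\Theta_n(\xi)|\le Ct^{-1}e^{-c\,d_1(\xi)t}\qquad(|n-T|\le T/2,\ \xi\in\operatorname{supp}\check\chi),$$
where $d_1$ is the distance to a fixed finite set. Decrease $c$ so that $c\,d_1\le1$ on $\operatorname{supp}\check\chi$.

Second, for $M'\ge1$ and large $T$,
$$\sum_{|n-T|>M't}|\Theta_n(\xi)|\le C/M'.$$
To see this, put $N=\lfloor T\rfloor$. By the tail bound $(\spadesuit)$ of \S4, the event $[|\fr_N-N|>\frac14M't\inf\fr]$ has probability at most $C/M'$. On it we use $\sum_n\chi_1(\fr_n-T)\le C$. Off it, $|\fr_n-T|\ge\frac12|n-T|\inf\fr$ for the $n$ in question, and the decay of $\chi_1$ suffices.

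Choose $M':=\max(M,e^{c\,d_1(\xi)t/2})$, which is at most $\sqrt T$ for large $T$. Use the first estimate for $Mt<|n-T|\le M't$ and the second beyond. We obtain
$$II\le C\int_{\R^\kappa}\min\big(M^{-1},e^{-c|u|/2}\big)\,du,$$
which tends to $0$ as $M\to\infty$.

Comparing two values of $M$ shows that $\int_{-M}^M\widetilde p(\zeta,y)\,dy$ converges uniformly in $\zeta$. The limit is a continuous version of the marginal density, so it is $p_\cS(\zeta)$. \qed

\section*{\S4 Conditional limit proposition}

Fix $\epsilon>0$. Let $k_1<\dots<k_m$ be the indices $k\ge0$ with $q_k\le N$ and $a_{k+1}>\epsilon t$. Put $Q_0:=1$, $Y_0:=N\alpha$, and for $1\le i\le m$, $Q_i:=q_{k_i}$ and
$$\tau_i:=\frac{\log Q_i}t,\quad\fa_i:=\frac{a_{k_i+1}}t,\quad\gamma_i:=Q_i\beta,\quad Y_i:=(-1)^{k_i}Q_iN\alpha .$$

\begin{claim}{Poisson lemma}
As $N\to\infty$, $\alpha$, $Y_0$ and $\{(\tau_i,\fa_i,\gamma_i,Y_i)\}_{1\le i\le m}$ converge jointly in distribution to independent limits. The first two are uniform on $\T$. The third is the Poisson process of intensity $\frac{12}{\pi^2}d\tau\,\fa^{-2}d\fa\,\varrho(d\gamma)\,dY$ on $[0,1]\times(\epsilon,\infty)\times\T^{\mathcal J}\times\T$.
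\end{claim}

\subsection*{Resonances}
For $h\ne0$,
$$\widehat{f_N}(h)=\frac{\widehat\nu(h)}{2\pi ih}\cdot\frac{e(hN\alpha)-1}{e(h\alpha)-1},\qquad
|\widehat{f_N}(h)|\le\frac V{|h|}\min\big(N,\|h\alpha\|^{-1}\big).$$
Call $h$ {\it $K$-resonant} if $0<|h|\le N$ and $|h|\,\|h\alpha\|<1/K$. Each $h\alpha$ is uniform on $\T$, so
\begin{equation*}\tag{$\dagger$}
\begin{gathered}
\PP(\text{some $h$ is $K$-resonant})\le Ct/K,\\
\E\sum_{h\text{ not $K$-resonant}}|\widehat{f_N}(h)|^2\le C(Kt+1).
\end{gathered}
\end{equation*}
With $K=Mt$, Chebyshev's inequality gives
\begin{equation*}\tag{$\spadesuit$}
\PP(|f_N|>Mt)\le C/M\qquad(M>0,\ N\ge2).
\end{equation*}

\subsection*{Proof of the proposition given the Poisson lemma}
Take $K=\epsilon t+2$. By Legendre's theorem, a resonant $h$ has the form $lq_k$ with $l^2q_k|\eta_k|<1/K$. Hence $k=k_i$ for some $i$, and $l^2\le\fa_i/\epsilon$.

By the Poisson lemma, $m$ and $\max\fa_i$ are tight, and with probability tending to $1$ we have $Q_i>t^2Q_{i-1}$ for $1\le i\le m$. So, with probability tending to $1$, the frequencies $lQ_i$ with $0<|l|\le t$ are distinct and include all the resonant ones. At these frequencies $l\eta_{k_i}\to0$ uniformly, whence
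$$t^{-1}\widehat{f_N}(lQ_i)=(1+o(1))\,(-1)^{k_i}\fa_i\,\frac{\widehat\nu(lQ_i)}{-4\pi^2l^2}\,\big(e(lQ_iN\alpha)-1\big).$$

Let $\nu_c$ be the non-atomic part of $\nu$. A given $q$ is one of $Q_1,\dots,Q_m$ with probability at most $2/(\epsilon tq)$. By Wiener's lemma, for each $l\ne0$,
$$\E\sum_{i=1}^m|\widehat{\nu_c}(lQ_i)|^2\le\frac2{\epsilon t}\sum_{q\le N}\frac{|\widehat{\nu_c}(lq)|^2}q\to0 .$$
The coefficients above are $O(\fa_i/l^2)$, so we may drop $\nu_c$ and restore the terms with $|l|>t$. This gives
$$\frac{f_N(x)}t=\sum_{i=1}^m(-1)^{k_i}\fa_i\big(H_{\gamma_i}(Q_ix+Q_iN\alpha)-H_{\gamma_i}(Q_ix)\big)+R_1(x)+R_2(x).$$
Here $\|R_1\|_{L^2(dx)}\to0$ in probability, and $\E\|R_2\|_{L^2(dx)}^2\le C\epsilon+o(1)$ by $(\dagger)$, with $C$ independent of $\epsilon$.

For Lipschitz functions $F_0,\dots,F_m$ on $\T$,
$$\int\prod_{i=0}^mF_i(Q_ix)\,dx=\prod_{i=0}^m\int F_i+O\big(\max_iQ_{i-1}/Q_i\big),$$
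with a constant depending on $m$ and the Lipschitz norms. This is seen by freezing all factors but the last on intervals of length $1/Q_m$, and iterating. Therefore, locally uniformly in $u$,
\begin{align*}
\psi_{N,h}(u/t)={}&1_{[h=0]}\prod_{j=1}^m\int e^{i\fa_j\ip u{H_{\gamma_j}(z+Y_j)-H_{\gamma_j}(z)}}dz\\
&+O(|u|\,\|R_2\|_{L^2(dx)})+o(1)
\end{align*}
in probability. For odd $k_j$ we have substituted $z+Y_j$ for $z$. By the Poisson lemma, the product converges, jointly with $(\alpha,N\alpha)$, to the part of $\Psi$ with $\fa>\epsilon$. Let $\epsilon\to0$. \qed

\section*{\S5 Poisson lemma}

\subsection*{The compensator}
We first show that, a.s.\ and weakly on $[0,1]\times\T^{\mathcal J}$,
\begin{equation*}\tag{$\ddagger$}
\frac1t\sum_{q_k\le N}(1+\rho_k)\,\delta_{(t^{-1}\log q_k,\ q_k\beta)}\ \to\ \frac{12}{\pi^2}\,\mathrm{Leb}\otimes\varrho .
\end{equation*}
Let $D\subset\T^{\mathcal J}$ be Borel, with $\varrho(\partial D)=0<\varrho(D)$. Consider the $O(t)$ indices with $q_k\le N$ and $q_k\beta\in D$. Let $W$ be the sum of $1+\rho_k$ over them, and let $W_n$ count those with $a_{k+1}\ge n$. By $(\clubsuit)$ and the strong law for bounded martingale differences, a.s.
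$$\frac W{n+1}-o(t)\le W_n\le\frac Wn+o(t).$$
For $n\ge3$, apply the counting theorem with $\omega(q)=1_D(q\beta)/(nq)$. The count is a.s.\ asymptotic to $\frac{12}{\pi^2n}\varrho(D)t$, and by Legendre's theorem it lies between $W_n$ and $W_{n-1}$. Letting $n\to\infty$ gives $W/t\to\frac{12}{\pi^2}\varrho(D)$.

The case $\varrho(D)=0$ follows by taking complements. Replacing $N$ by $N^\tau$ and using countably many $D$ proves $(\ddagger)$.

\subsection*{The points without their phases}
Let $G\ge0$ be continuous on $[0,1]\times[\epsilon,\infty]\times\T^{\mathcal J}$. Put $X_{k_i}:=e^{-G(\tau_i,\fa_i,\gamma_i)}$, and $X_k:=1$ for all other $k$. Then $X_k$ is $\F_{k+1}$-measurable. By $(\clubsuit)$, uniformly on $[q_k\le N]$,
$$1-\E(X_k\mid\F_k)=\frac{1+\rho_k}t\int_\epsilon^\infty\big(1-e^{-G(t^{-1}\log q_k,\fa,q_k\beta)}\big)\frac{d\fa}{\fa^2}+o(1/t).$$
So $\prod_k\E(X_k\mid\F_k)$ is bounded below for large $N$. By $(\ddagger)$ it tends a.s.\ to the constant
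$$\Lambda:=\exp\Big(-\frac{12}{\pi^2}\int(1-e^{-G})\,d\tau\,\fa^{-2}d\fa\,d\varrho\Big).$$
The martingale $\cM_n:=\prod_{k<n}X_k/\E(X_k\mid\F_k)$ is thus uniformly bounded, and
$$\E\big(|\cM_{k+1}-\cM_k|\bigm|\F_k\big)\le C/t,\qquad\E\Big|\prod_kX_k-\Lambda\cM_\infty\Big|\to0 .$$

Let $\theta\in C(\T)$. For each fixed $n$ we have $\cM_n\to1$ in $L^1$. Approximating $\theta$ by $\F_n$-measurable functions, we get $\E(\theta(\alpha)\prod_kX_k)\to\Lambda\int\theta$. This proves the lemma for $\alpha$ and the points $(\tau_i,\fa_i,\gamma_i)$. In particular, $\min_iQ_i/Q_{i-1}\to\infty$ in probability.

\subsection*{The phases}
Fix $i\ge0$ and integers $l_0,\dots,l_i$ with $l_i\ne0$. It remains to prove
\begin{equation*}\tag{$\sharp$}
\E\Big(1_{[m\ge i]}\,\theta(\alpha)\,\cM_\infty\,e(l_0Y_0+\dots+l_iY_i)\Big)\to0 .
\end{equation*}
Indeed, Laplace functionals determine measures on configurations. So $(\sharp)$ implies that in any subsequential limit the phases are, given everything else, independent and uniform.

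On $[m\ge i]$ we have $\sum l_jY_j=hN\alpha$ for an integer $h$ with $|h|\le CQ_i$. Also $|h|\ge Q_i/2$ outside an event of probability $o(1)$. Fix $0<\delta<\frac18$. At a cost of $O(\delta)+o(1)$, restrict to $\Omega:=[m\ge i,\ Q_i\le N^{1-4\delta}]$. On $\Omega$ put
$$n^\pm:=\min\{k:\ q_k\ge N^{\pm\delta}(NQ_i)^{1/2}\},$$
and put $n^\pm:=\infty$ elsewhere. Both thresholds exceed $Q_i$. So $n^\pm$ are stopping times, and $\Omega$ and $h1_\Omega$ are $\F_{n^-}$-measurable.

On an atom of $\F_{n^+}$ in $\Omega$, the phase $hN\alpha$ varies by $O(N^{-2\delta})$ and $\theta$ by $o(1)$. So we may replace $\cM_\infty$ by $\cM_{n^+}$. Since $n^+-n^-\le6\delta t+2$, we may then replace $\cM_{n^+}$ by $\cM_{n^-}$, at a cost of $O(\delta)+o(1)$.

On an atom of $\F_{n^-}$ in $\Omega$, the function $\theta$ again varies by $o(1)$, and integration gives
$$\big|\E\big(e(hN\alpha)\mid\F_{n^-}\big)\big|\le\frac{q_{n^-}^2}{|h|N}.$$
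With probability $1-O(1/t)$, we have $a_{k+1}\le t^2$ whenever $q_k\le N$. So the last bound is $O(t^4N^{-2\delta})$ outside an event of probability $o(1)$. Letting $N\to\infty$ and then $\delta\to0$ proves $(\sharp)$. \qed

\section*{\S6 Deviation lemma}

We first bound twisted ergodic sums for a fixed angle: each ``good'' index $k$ gains a definite factor. We then show that a random angle has many good indices.

\subsection*{Twisted sums}
Fix $V,R,c_0>0$ and $0<\delta<\frac14$. Let $g:\T\to\R^\kappa$ be right continuous, of variation at most $2V$. Suppose that $dg$ is the sum of an atom $-\Delta$ at $0$ and a measure whose variation is dominated by a measure $\lambda$. Let $\xi$ satisfy
$$0<|\xi|\le R,\qquad|e^{i\ip\xi\Delta}-1|\ge c_0|\xi|.$$
For any $\omega\in\R$, put $w:=e^{i(\ip\xi g+\omega)}$ and
$$w_n(x):=\prod_{j<n}w(x+j\alpha),\qquad\Sigma_n:=\sum_{j<n}w_j,$$
with indices starting at $0$. Given $L$, call $k$ {\it good} if
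$$\lambda\{s:\ \|q_ks\|\le\delta\}\le c_0/8\quad\text{and}\quad a_{k+1}\ge L/|\xi| .$$
Let $\Gamma_n$ be the number of good indices among $2,4,\dots,2n$, and put $\vartheta:=1-\delta/40$.

\begin{claim}{Cancellation lemma}
There is $L=L(V,R,c_0,\delta)\ge R$ such that, for every irrational $\alpha$ and $n\ge0$,
$$\|\Sigma_{q_k}\|_\infty\le\vartheta^{\Gamma_n}q_k\qquad(k=2n+1,\ 2n+2).$$
\end{claim}

\begin{proof}
Since $\Sigma_{n+n'}(x)=\Sigma_n(x)+w_n(x)\Sigma_{n'}(x+n\alpha)$, the norms $\|\Sigma_n\|_\infty$ are subadditive.

{\it One good index.} Take $L\ge40R/\delta$ and let $k$ be good. Write $q,a,\eta$ for $q_k,a_{k+1},\eta_k$, so that $a\delta\ge40$. Put $\mathfrak m:=\max_{n\le q}\|\Sigma_n\|_\infty$. Fix $x$ and set
$$x_j:=x+j\eta,\qquad\zeta_j:=w_q(x_j),\qquad W_j:=w_{jq}(x).$$
Then $W_{j+1}=\zeta_jW_j$ and $\Sigma_{aq}(x)=\sum_{j<a}W_j\Sigma_q(x_j)$.

The half-open arcs between $x+n\alpha$ and $x+n\alpha+\eta$, for $0\le n<aq$, are disjoint. Also, by telescoping,
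\begin{multline*}
\Sigma_q(x)-\Sigma_q(x')\\
=\sum_{n<q}w_n(x')\big(w(x+n\alpha)-w(x'+n\alpha)\big)\Sigma_{q-n-1}(x+(n+1)\alpha).
\end{multline*}
It follows that
\begin{equation*}\tag{$\flat$}
\sum_{j<a}|\zeta_{j+1}-\zeta_j|\le2V|\xi|,\qquad
\sum_{j<a}|\Sigma_q(x_{j+1})-\Sigma_q(x_j)|\le2V|\xi|\mathfrak m .
\end{equation*}

Next we find a long run of indices on which $\zeta_j$ stays away from $1$. Put $G^\pm:=\sum_{n<q}g\big((n\pm\delta/2)/q\big)$. As $k$ is good, $|G^+-G^-+\Delta|\le c_0/8$. So the numbers $\zeta^\pm:=e^{i(\ip\xi{G^\pm}+q\omega)}$ are at least $\frac78c_0|\xi|$ apart. One of them is at distance at least $\frac7{16}c_0|\xi|$ from $1$. Say it is $\zeta^+$; the other case is symmetric.

Suppose that $qx_j\in[\delta/4,3\delta/4]$ mod $1$. Since $q|\eta|<1/a\le\delta/40$, the points $x_j+n\alpha$, $0\le n<q$, lie one in each of the arcs $(l/q,(l+\delta)/q)$. These arcs omit $0$, so $|g_q(x_j)-G^+|\le c_0/8$. Hence
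$$|\zeta_j-1|\ge c_0|\xi|/4 .$$

The points $qx_0,\dots,qx_{a-1}$ go less than once round the circle, in steps shorter than $1/a$, and leave a final gap shorter than $3/a$. So at least $a\delta/2-3$ of them lie in $[\delta/4,3\delta/4]$, and their indices form at most two intervals. One of these intervals, $\mathcal I$, has at least $a\delta/5$ elements. Now
$$\sum_{j\in\mathcal I}W_j\Sigma_q(x_j)=\sum_{j\in\mathcal I}(W_{j+1}-W_j)\frac{\Sigma_q(x_j)}{\zeta_j-1}.$$
By partial summation and $(\flat)$, this has modulus at most $C_1\mathfrak m/|\xi|$, where $C_1:=8(1+VR)/c_0+32V/c_0^2$. Bounding the other terms trivially,
\begin{equation*}\tag{$\natural$}
\|\Sigma_{aq}\|_\infty\le a(1-\delta/5)\|\Sigma_q\|_\infty+C_1a\mathfrak m/L .
\end{equation*}

{\it Induction.} Take also $L\ge60C_1/\delta$. The case $n=0$ is trivial. Assume the lemma up to $n-1$, and put $k=2n$, $b=\vartheta^{\Gamma_{n-1}}$. If $k$ is not good, subadditivity gives the claim for $n$.

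Suppose that $k$ is good. For $0\le j<k$ we have
$$\|\Sigma_{q_j}\|_\infty\le b\,\vartheta^{-(k-j)/2}q_j,\qquad q_{j+1}\le2^{1-(k-j)/2}q_k .$$
Every positive integer below $q_k$ is a sum $\sum_{j<k}n_jq_j$ with $0\le n_jq_j\le q_{j+1}$. As $2\sum_{l\ge1}(2\vartheta)^{-l/2}\le6$, we get $\mathfrak m\le6bq_k$. So $(\natural)$ gives $\|\Sigma_{aq}\|_\infty\le(1-\delta/10)\,b\,aq$.

Since $a_{j+1}q_j\ge q_{j+1}/2$, subadditivity now gives
$$\|\Sigma_{q_{k+1}}\|_\infty\le(1-\tfrac\delta{20})\,bq_{k+1},\qquad\|\Sigma_{q_{k+2}}\|_\infty\le(1-\tfrac\delta{40})\,bq_{k+2}.$$
This is the claim for $n$.
\end{proof}

\subsection*{Escape from zero}
For $s\in\T$ put $D_k(s):=\max(\|q_ks\|,\|q_{k-1}s\|)$. This is positive if $s\ne0$, because $q_k$ and $q_{k-1}$ are coprime.

\begin{claim}{Escape lemma}
For each $\epsilon>0$ there are $\delta_0,C,c>0$ such that, for all $s\ne0$ and $n\ge1$,
$$\PP\big(\#\{0\le k<n:\ D_k(s)<\delta_0\}\ge\epsilon n\big)\le C\|s\|^{-1/4}e^{-cn}.$$
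\end{claim}

\begin{proof}
Let $u,v\in[-\frac12,\frac12]$ represent $q_ks$ and $q_{k-1}s$, and let $p'_j/q'_j$ be the convergents of $\alpha_k$. For $m\ge1$, the numbers
$$u':=q'_mu+p'_mv,\qquad v':=q'_{m-1}u+p'_{m-1}v$$
represent $q_{k+m}s$ and $q_{k+m-1}s$. They satisfy
$$u'+\alpha_{k+m}v'=(q'_m+q'_{m-1}\alpha_{k+m})(u+\alpha_kv).$$
If $4q'_mD_k\le1$, then $|u'|,|v'|\le\frac12$, so $D_{k+m}\ge\frac12q'_m|u+\alpha_kv|$. Otherwise, inverting the unimodular matrix gives $D_{k+m}\ge D_k/(2q'_m)\ge\frac18(q'_m)^{-2}$.

Put $Z_k:=D_k^{-1/4}$. We have $q'_m\ge2^{(m-1)/2}$ and $\int_0^1|u+yv|^{-1/4}dy\le CZ_k$. With $(\clubsuit)$, this gives
$$\E(Z_{k+m}\mid\F_k)\le C2^{-m/8}Z_k+2C_0^m$$
for an absolute $C$. Fix $m$ so that the right side is at most $\frac14Z_k+C_2$, with $C_2=2C_0^m$. For any $K\ge C_2$,
$$\E(Z_{k+m}+K\mid\F_k)\le(1+C_2/K)\,2^{-1_{[Z_k\ge8K]}}\,(Z_k+K).$$

For $0\le j<m$, let $n_j$ count the $k<n$ with $k\equiv j$ mod $m$ and $Z_k\ge8K$. Iterate the last inequality along this residue class. Since $\E Z_j\le CZ_0=C\|s\|^{-1/4}$,
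$$\E\,2^{n_j}\le C\|s\|^{-1/4}(1+C_2/K)^n .$$
Choose $K$ with $1+C_2/K<2^{\epsilon/m}$ and put $\delta_0:=(8K)^{-4}$. The event in the lemma forces some $n_j\ge\epsilon n/m$, so Markov's inequality finishes the proof.
\end{proof}

\subsection*{Proof of the deviation lemma}\ 

{\it Reduction to twisted sums.} For $y\in\T$ put $g^y(x):=f(x+y)-f(x)$. The integrand $F(x):=e(hx)e^{i\ip\xi{f_N(x)}}$ satisfies
$$F(x+\alpha)=w(x)F(x),\qquad w:=e(h\alpha)\,e^{i\ip\xi{g^{N\alpha}}}.$$
By translation invariance, $\int F=\frac1q\int F\,\Sigma_q$ for every $q\ge1$. Hence
$$|\psi_{N,h}(\xi)|\le\|\Sigma_q\|_\infty/q .$$

Under ({\tt Af}), $g^y$ takes values in a coset of $\HH$. Changing $\xi$ by an element of $\HH^\perp$ then only multiplies $w$ by a constant, which the cancellation lemma allows. So we may assume that $0<|\xi|=d(\xi)\le R$.

There are finitely many jumps and a $c_0>0$ such that each such $\xi$ satisfies $|e^{i\ip\xi\Delta}-1|\ge c_0|\xi|$ for one of these jumps $\Delta$. Near $0$ this follows from ({\tt J}), and elsewhere from compactness. Fix the jump, and translate $f$ so that it sits at $0$. The cancellation lemma applies to $g^y$ with
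$$\lambda=\lambda_y:=|\nu|(\cdot+y)+|\nu|\big|_{\T\setminus\{0\}},$$
and with a $\delta$ to be chosen below. It gives
$$\sup_h|\psi_{N,h}(\xi)|\le\vartheta^{\Gamma_n(\alpha,N\alpha)}\qquad(n\ge0),$$
where $\Gamma_n(\cdot,y)$ is $\F_{2n+1}$-measurable for each $y$.

{\it Decoupling $N\alpha$ from $\alpha$.} Take $n:=\lfloor t/(16\log C_0)\rfloor$. Since $\E(q_k^{1/2})\le C_0^k$, we have $\PP(2q_{2n+1}^2>N)\le CN^{-1/8}$. Outside this event, the atoms of $\F_{2n+1}$ have length at least $1/N$. On each of them $N\alpha$ mod $1$ has conditional density at most $2$. Therefore
$$\E\sup_h|\psi_{N,h}(\xi)|\le CN^{-1/8}+2\iint\vartheta^{\Gamma_n(\alpha,y)}\,d\alpha\,dy .$$
It remains to bound the double integral by $Ce^{-c|\xi|n}$.

{\it Choice of constants.} Put $\varepsilon:=c_0/32$. Let $\lambda'$ and $\lambda''$ be the restrictions of $|\nu|$ to the nonzero rational points and to the irrational points of $\T$. Choose in turn:
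\begin{itemize}
\item an integer $\ell_1\ge1$ with $\lambda'\{s:\ell_1s\ne0\}\le\varepsilon$;
\item an integer $n_0\ge2V/\varepsilon$, and then $\ell_2:=n_0\ell_1$ and $\ell:=\ell_2!$;
\item $\delta_1>0$ with $\lambda''\{s:\|\ell s\|<\delta_1\}\le\varepsilon$;
\item $\delta_0$ from the escape lemma, for $\epsilon=\varepsilon/(16V)$;
\item $0<\delta<1/(4\ell_1)$ with $2\ell_2\ell\delta<\delta_0$.
\end{itemize}
Let $\lambda^*_y$ be the sum of $|\nu|(\cdot+y)$ and the restriction of $\lambda''$ to $[\|\ell s\|\ge\delta_1]$. It has mass at most $2V$, and
\begin{equation*}\tag{$\circledast$}
\iint\|\ell s\|^{-1/4}\,\lambda_y^*(ds)\,dy<\infty .
\end{equation*}
Apart from a mass of at most $2\varepsilon$, the measure $\lambda_y-\lambda_y^*$ is carried by the points $s\ne0$ with $\ell_1s=0$. Call $k$ {\it ready} if
$$\lambda_y^*\{s:\ D_k(\ell s)<\delta_0\}\le\varepsilon .$$
For fixed $y$, this event lies in $\F_k$.

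{\it Many indices are ready.} Let $\Gamma'_n$ count the ready indices among $1,3,\dots,2n-1$. If $\Gamma_n'<n/2$, then
$$\int\#\{k<2n:\ D_k(\ell s)<\delta_0\}\,\lambda_y^*(ds)\ge\varepsilon n/2 .$$
The points $s$ where the integrand is below $2n\epsilon$ contribute at most $\varepsilon n/4$. So the remaining points have $\lambda^*_y$-mass at least $\varepsilon/8$. By the escape lemma and $(\circledast)$, this mass has mean at most $Ce^{-cn}$ over $(\alpha,y)$. Hence $[\Gamma'_n<n/2]$ has measure at most $Ce^{-cn}$.

{\it A ready index may be followed by a good one.} Let $k$ be ready. As $q_k$ and $q_{k-1}$ are coprime, there is a residue class of $a$ mod $\ell_1$ for which $q(a):=aq_k+q_{k-1}$ is coprime to $\ell_1$. Consider its $n_0$ members in $[1,\ell_2]$. For each of them, $\|q(a)s\|\ge1/\ell_1>\delta$ whenever $s\ne0$ and $\ell_1s=0$.

Suppose that $\|q(a)s\|\le\delta$ and $\|q(a')s\|\le\delta$ for two distinct members. We have
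$$(a-a')q_k=q(a)-q(a'),\qquad(a-a')q_{k-1}=aq(a')-a'q(a),$$
and $a-a'$ divides $\ell$. So $D_k(\ell s)\le2\ell_2\ell\delta<\delta_0$.

Thus the $n_0$ sets $\{s:\|q(a)s\|\le\delta,\ D_k(\ell s)\ge\delta_0\}$ are disjoint. One of them has $\lambda_y^*$-mass at most $2V/n_0\le\varepsilon$. For the corresponding $a$,
$$\lambda_y\{s:\ \|q(a)s\|\le\delta\}\le2\varepsilon+\varepsilon+\varepsilon=c_0/8 .$$
So $k+1$ is good if $a_{k+1}=a$ and $a_{k+2}\ge L/|\xi|$. Given $\F_k$, this has probability at least $\frac1{4\ell_2^2}\cdot\frac{|\xi|}{2L}$.

{\it Conclusion.} Put $c_1:=(1-\vartheta)/(8L\ell_2^2)$. By the last step, for each $y$ the sequence $\vartheta^{\Gamma_j}e^{c_1|\xi|\Gamma'_j}$ is a supermartingale for $(\F_{2j+1})_{j\ge0}$, starting at $1$. Therefore
$$\iint\vartheta^{\Gamma_n}\,d\alpha\,dy\le e^{-c_1|\xi|n/2}+Ce^{-cn}.$$
Since $|\xi|\le R$, this proves the deviation lemma. \qed

\subsection*{Remark}
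For $f=1_{[0,r)}-r$ with $r$ irrational, use the jump at $0$, take $\ell_1=1$, and take $\lambda_y^*=\lambda_y$. Then $r$ enters the proof only through $(\circledast)$. So $c$ and $\ell$ do not depend on $r$, and $C=O(\|\ell r\|^{-1/4})$, which is integrable in $r$.

\end{document}
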